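\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SZ}{\mathscr{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Left tail of the stochastic heat flow]{Harmonic moments and sharp left tail asymptotics for the critical 2d stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\SZ$ be the critical two-dimensional stochastic heat flow at a fixed time, with flat data. We prove that the mass $\SZ(\varphi)$ of a compactly supported test function satisfies
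$\log\PP(\SZ(\varphi)\le e^{-x})\sim-\frac{3+2\sqrt2}{12}\,x^3/\log x$ as $x\to\infty$, and we deduce the growth of its harmonic moments. We also prove that the average of $\SZ$ over a disc of radius $r\to0$ has $p$-th moment $(\log\frac1r)^{p(p-1)/2+o(1)}$ for every real $p$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The critical two-dimensional stochastic heat flow (SHF) is the measure-valued process which gives a meaning to the heat equation with multiplicative space-time white noise in the plane. The critical window was found by Bertini and Cancrini \cite{BC}. The flow was constructed by Caravenna, Sun and Zygouras \cite{CSZ23} from directed polymers, and Tsai \cite{Tsai} obtained it as the limit of the mollified equation. An account of the subject is given in \cite{CSZ24}.

The large values of the flow have been studied through its integer moments; see Gu, Quastel and Tsai \cite{GQT}, Liu and Zygouras \cite{LZ}, and Ganguly and Nam \cite{GN}. The small values are less well understood, although they matter as soon as one takes logarithms, as in the KPZ equation (on which see \cite{KPZ}). Strict positivity was proved by Clark and Tsai \cite{CT} and by Nakashima \cite{Nak}, whose bound on the left tail makes the logarithm integrable. As Berger, Turchi and Zygouras \cite{BTZ} point out, that bound gives no information on negative moments. Here we determine the logarithmic asymptotics of the left tail and of the negative moments, with their constants.

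We first define the model. Let $\xi$ be a white noise on $\R_+\times\R^2$, with law $\PP$. The symbols $\bP$ and $\bE$ refer to random paths, which are independent of $\xi$. Let $j$ be a smooth radial probability density supported in the unit disc. Fix $T>0$ and $\varrho\in\R$, and set
\[
j_\eps=\eps^{-2}j(\cdot/\eps),\qquad J_\eps=j_\eps*j_\eps,\qquad
\beta^2=\beta_\eps^2=\frac{2\pi}{|\log\eps|}+\frac{\varrho}{|\log\eps|^2}.
\]
For small $\eps$, the number $\beta_\eps$ increases with $\eps$, and
\begin{equation}\label{beta}
4\pi/\beta_\eps^2=\log(1/\eps^2)+O(1).
\end{equation}
To a continuous path $X:[0,T]\to\R^2$ we attach
\[
v_X(t,y)=\beta j_\eps(y-X_t),\qquad \cE(X)=\exp\big(\xi(v_X)-\tfrac12\|v_X\|^2\big),
\]
where $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2([0,T]\times\R^2)$. Then $\EE\,\cE(X)=1$ and
\begin{equation}\label{cov}
\EE\,\cE(X)\cE(X')=e^{L_T(X,X')},\qquad L_t(X,X')=\beta^2\int_0^tJ_\eps(X'_s-X_s)\,ds\ge0 .
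\end{equation}
Let $B$ be a planar Brownian motion, started at $z$ under $\bP_z$, and let $p_t$ be its transition density. The Feynman--Kac formula for the mollified equation leads to
\[
Z_\eps(\varphi,\psi)=\int\varphi(z)\,\bE_z\big[\cE(B)\psi(B_T)\big]\,dz .
\]
This defines a random measure $Z_\eps$ on $\R^2\times\R^2$ with mean $p_T(y-z)\,dz\,dy$.

We use two known facts. By \cite{Tsai}, $Z_\eps$ converges in law as $\eps\to0$, for the vague topology, to the SHF $\SZ$ between times $0$ and $T$, which has the same mean. Every value of the coupling parameter of the flow corresponds to some $\varrho$. By \cite{GQT}, for every $T>0$, every $n\in\mathbb N$ and every bounded compactly supported $\chi\ge0$,
\begin{equation}\label{GQT}
\limsup_{\eps\to0}\EE Z_\eps(\chi,\chi)^n<\infty .
\end{equation}
We write $\SZ(\varphi)=\SZ(\varphi,1)$ and $Z_\eps(\varphi)=Z_\eps(\varphi,1)$. By time reversal, $\SZ(\varphi)$ has the law of the integral of $\varphi$ against the flow started from Lebesgue measure.

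Constants $C$ and terms $o(1)$ never depend on $\eps$. The words ``for small $\eps$'' allow the threshold to depend on all the other parameters.

We begin with the existence of harmonic moments, for which we assume:

\vskip0.2cm\noindent\textbf{A1.} The functions $\varphi,\psi\ge0$ are bounded and measurable, neither vanishes almost everywhere, and $\varphi$ has compact support.

\begin{theorem}\label{thm1}
Assume \textbf{A1} and let $W=\SZ(\varphi,\psi)/\EE\SZ(\varphi,\psi)$. Then $\EE W^p<\infty$ for all $p\in\R$, and the function $p\mapsto\frac{\log\EE W^p}{p(p-1)}$ is non-decreasing on $\R\setminus\{0,1\}$. In particular,
\[
\EE W^{-\lambda}\le(\EE W^2)^{\lambda(\lambda+1)/2},\qquad\lambda>0.
\]
\end{theorem}

Theorem \ref{thm1} is a quick consequence of a Gaussian inequality of W.-K.~Chen \cite{Chen}, and its proof contains no new idea. It bounds $\PP(W\le e^{-x})$ by $Ce^{-cx^2}$. Our main result shows that the true tail is much thinner. It requires one more condition:

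\vskip0.2cm\noindent\textbf{A2.} The function $\varphi$ is bounded below by a positive constant on some disc.

\begin{theorem}\label{thm2}
Assume \textbf{A1}, with $\psi=1$, and \textbf{A2}. Then
\[
\lim_{x\to\infty}\frac{\log x}{x^3}\,\log\PP\big(\SZ(\varphi)\le e^{-x}\big)=-\frac{3+2\sqrt2}{12}.
\]
\end{theorem}

The limit depends neither on $\varphi$, nor on the time, nor on the coupling parameter. It determines the growth of the harmonic moments.

\begin{corollary}\label{cor}
Under the conditions of Theorem \ref{thm2}, as $\lambda\to\infty$,
\[
\log\EE\SZ(\varphi)^{-\lambda}\sim\frac{4-2\sqrt2}{3}\,\lambda^{3/2}\sqrt{\log\lambda}.
\]
\end{corollary}

The last result is about small scales. Let $\varphi_r$ be the uniform probability density on the disc of radius $r$ centred at the origin. Liu and Zygouras \cite{LZ} proved that, for every integer $n\ge2$,
\begin{equation}\label{LZ}
\EE\SZ(\varphi_r)^n=\big(\log\tfrac1r\big)^{n(n-1)/2+o(1)},\qquad r\to0.
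\end{equation}
The extension to real exponents, negative ones included, is conjectured in \cite{BTZ}, where the exponents in $(0,1)$ are studied. We prove it.

\begin{theorem}\label{thm3}
For every $p\in\R$, as $r\to0$,
\[
\EE\SZ(\varphi_r)^p=\big(\log\tfrac1r\big)^{p(p-1)/2+o(1)}.
\]
\end{theorem}

Our focus on harmonic moments follows the work of Grama, Liu and Miqueu \cite{GLM} on branching processes in a random environment. They write the logarithm of the population as an explicit random walk plus the logarithm of a variable of mean one, control the latter by its harmonic moments, and reach rare events by changing the law of the environment. The analogue of their decomposition is \eqref{decomp} below. The branching recursion which gives them harmonic moments is not available here, and Gaussian convexity takes its place. After our change of measure, the mass is again governed by an associated random walk (Lemma \ref{lem-control}).

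Two ingredients are borrowed. Size-biasing combined with a change of measure is a standard tool for polymers, and was applied to the SHF in \cite{BCT}. Truncated parabolic potentials, and the exponent $2+d/2$ in dimension $d$, come from the optimal fluctuation method of the physics literature \cite{KK}; the exponent $5/2$ for $d=1$ was proved by Corwin and Ghosal \cite{CG}.

The new difficulty is the following. A deterministic shift of the noise with a fixed effect on $Z_\eps$ has a cost of order $\beta_\eps^{-2}$, which diverges. The relevant coupling is instead
\begin{equation}\label{g}
g(\tau)=\frac{4\pi}{\log(1/\tau)},
\end{equation}
for a time scale $\tau$ depending on $x$. In the upper bound we impose this scale by giving the paths a random velocity, renewed after each time $\tau$. In the lower bound we shift the noise by a multiple of the solution itself, restarted after each time $\tau$. The two constructions give the same constant.

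Section \ref{sec2} treats harmonic moments and contains the proof of Theorem \ref{thm1}. The upper bound of Theorem \ref{thm2} is obtained in Section \ref{sec3}. In Section \ref{sec4} we build the change of measure and complete the remaining proofs.

\section{Harmonic moments of the flow}\label{sec2}

We call \emph{normalized chaos} any variable $W=\bE\,\cE(X)$, where $X$ is a random continuous path with an arbitrary law. Thus $\EE W=1$. In Sections \ref{sec21} and \ref{sec22} we study variables of the form
\begin{equation}\label{F}
F=\sum_{i=1}^mw_i\log W_i,\qquad w_i>0,\quad\sum_{i=1}^mw_i=1,
\end{equation}
where each $W_i$ is a normalized chaos. Theorem \ref{thm1} is proved in Section \ref{sec23}.

\subsection{Gaussian convexity}\label{sec21}
The following lemma is the theorem of Chen \cite{Chen} in our setting. It refines a small deviation inequality of Paouris and Valettas \cite{PV}. We recall its short proof.

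\begin{lemma}\label{lem-chen}
For $F$ as in \eqref{F}, the function $\Phi(p)=p^{-1}\log\EE e^{pF}$, with $\Phi(0)=\EE F$, is convex on $\R$.
\end{lemma}

\begin{proof}
Consider first $F=f(\mathsf B_1)$, where $f$ is convex and Lipschitz on $\R^n$ and $\mathsf B$ is a Brownian motion in $\R^n$. The formula of Bou\'e and Dupuis \cite{BD} states that
\[
\log\EE e^{pF}=\sup_u\EE\Big[pf\Big(\mathsf B_1+\int_0^1u\Big)-\frac12\int_0^1|u|^2\Big],
\]
where $u$ runs over the square integrable progressive processes. Hence, for $p>0$,
\begin{align*}
\Phi(p)&=\sup_u\EE\Big[f\Big(\mathsf B_1+p\int_0^1u\Big)-\frac p2\int_0^1|u|^2\Big],\\
\Phi(-p)&=\inf_u\EE\Big[f\Big(\mathsf B_1+\int_0^1u\Big)+\frac1{2p}\int_0^1|u|^2\Big].
\end{align*}
The first expectation is convex in $p$, and the second is jointly convex in $(u,p)$. So $\Phi$ is convex on each half-line. Being smooth, it is convex on $\R$.

In general, condition each $W_i$ on the first $n$ coordinates of $\xi$ in an orthonormal basis. This replaces $v_X$ by its projection, and $F$ becomes a convex Lipschitz function of these coordinates. The conditioned variables converge almost surely as $n\to\infty$. Since $\|v_X\|^2=\beta^2TJ_\eps(0)$ for all $X$, Jensen's inequality bounds their moments of every real order uniformly in $n$. Therefore the functions $\Phi$ converge pointwise.
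\end{proof}

Take $F=\log W$ for a normalized chaos $W$. Then $\Phi(1)=0$, so the slope $\Phi(p)/(p-1)$ is non-decreasing. In other words,
\begin{equation}\label{mono}
p\mapsto\frac{\log\EE W^p}{p(p-1)}\quad\text{is non-decreasing.}
\end{equation}
With $\sigma^2=\log\EE W^2$, comparison with $p=2$ gives
\begin{equation}\label{harm}
\EE W^{-\lambda}\le e^{\lambda(\lambda+1)\sigma^2/2}\quad(\lambda>0),\qquad\EE\log W\ge-\sigma^2/2.
\end{equation}
For general $F$ we have $\Phi(-\lambda)\ge\Phi(0)-\lambda\Phi'(0)$ and $\Phi'(0)=\frac12\Var F$. By Markov's inequality,
\begin{equation}\label{subg}
\PP(F\le\EE F-y)\le\exp\Big(-\frac{y^2}{2\Var F}\Big),\qquad y>0.
\end{equation}

\subsection{Auxiliary results}\label{sec22}
We shall need \eqref{subg} with a variance which can be computed from \eqref{cov}.

\begin{lemma}\label{lem-var}
Let $F$ be as in \eqref{F}, and suppose that $\Var(\sum_iw_iW_i)\le\nu\le1$. There is a constant $C$, depending only on $w_1,\dots,w_m$, such that for all $y>0$,
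\[
\PP(F\le-C-y)\le\exp\Big(-\frac{y^2}{2\nu(1+C\nu^{1/8})}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{cov} the covariances of the $W_i$ are non-negative. So $\sigma_i^2=\log\EE W_i^2\le\nu/w_i^2$. From \eqref{harm} we get $\EE F\ge-C\nu$ and
\[
\PP(\log W_i\le-\sigma_i^2/2-y)\le e^{-y^2/(2\sigma_i^2)} .
\]
Hence $\EE(F^-)^3\le C\nu^{3/2}$.

Let $U=\sum_iw_i(W_i-1)$ and $\Delta=F^--U^-$. Since $F\le U$, we have
\[
0\le\Delta\le\min(U-F,F^-),\qquad|F|\le|U|+\Delta .
\]
By the Cauchy--Schwarz inequality, $\EE\Delta^2\le(\EE\Delta)^{1/2}(\EE\Delta^3)^{1/2}\le C\nu^{5/4}$. Thus $(\EE F^2)^{1/2}\le\nu^{1/2}+C\nu^{5/8}$, and \eqref{subg} gives the result.
\end{proof}

Next we extend the two known facts to our test functions.

\begin{lemma}\label{lem-conv}
Under \textbf{A1}, $Z_\eps(\varphi,\psi)$ converges in law to $\SZ(\varphi,\psi)$, and each of its positive moments stays bounded as $\eps\to0$.
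\end{lemma}

\begin{proof}
For the first claim, approximate $\varphi\otimes\psi$ by continuous compactly supported functions in $L^1$ of the common mean measure.

For the second, let $Q$ be a square containing the support of $\varphi$, and tile the plane by its translates $Q+k$. The $n$-th moment of $Z_\eps(\one_Q,\one_{Q+k})$ is an integral of $\exp(\sum_{i<i'}L_T(B^i,B^{i'}))$ over $n$ Brownian paths from $Q$ to $Q+k$. Adding the drift $kt/T$ to all the paths does not change this integrand. So the Cameron--Martin formula gives
\[
\|Z_\eps(\one_Q,\one_{Q+k})\|_{L^n(\PP)}\le e^{C|k|-|k|^2/(2T)}\,\|Z_\eps(\one_Q,\one_Q)\|_{L^n(\PP)}.
\]
Sum over $k$ and use \eqref{GQT}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec23}
The variable $W_\eps=Z_\eps(\varphi,\psi)/\EE Z_\eps(\varphi,\psi)$ is a normalized chaos. By Lemma \ref{lem-conv} and \eqref{harm}, it converges in law to $W$, and its moments of every real order stay bounded. Hence $W>0$ almost surely and $\EE W_\eps^p\to\EE W^p<\infty$ for all $p\in\R$. It remains to let $\eps\to0$ in \eqref{mono}.\qed

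\section{The upper bound for the left tail}\label{sec3}

Here we prove one half of Theorem \ref{thm2}. In Section \ref{sec31} we construct a random path whose chaos has a small variance. In Section \ref{sec32} we compare this chaos with $Z_\eps(\varphi)$.

The following notation serves in Section \ref{sec4} as well. Given $s_0>0$ and an integer $N$, define $\eta>0$ by $(1+\eta)^N=1+T/s_0$, and set
\begin{equation}\label{grid}
s(t)=t+s_0,\qquad s_n=s_0(1+\eta)^n,\qquad t_n=s_n-s_0,\qquad\tau_n=t_{n+1}-t_n=\eta s_n .
\end{equation}
Thus $0=t_0<\dots<t_N=T$. For Theorem \ref{thm2} we take $x$ large and put
\begin{equation}\label{param}
\begin{gathered}
\ell=\log x,\qquad s_0=\frac{\sqrt\ell}{x},\qquad\Lambda(t)=\log\frac{x}{s(t)},\\
I=\int_0^T\frac{dt}{s(t)\sqrt{\Lambda(t)}},\qquad a(t)=\frac{x}{I\sqrt{\Lambda(t)}} .
\end{gathered}
\end{equation}
The function $\Lambda$ decreases from $\Lambda(0)\sim2\ell$ to $\Lambda(T)\sim\ell$. Hence $I=2\sqrt{\Lambda(0)}-2\sqrt{\Lambda(T)}\sim2(\sqrt2-1)\sqrt\ell$, and $a(t)$ is of order $x/\ell$ uniformly in $t$. Moreover,
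\begin{equation}\label{ints}
\int_0^T\frac as\,dt=x,\qquad\int_0^T\frac{dt}{\Lambda as}=\frac{I^2}{x},\qquad\int_0^T\frac{\Lambda a^3}{s}\,dt=\frac{x^3}{I^2}.
\end{equation}
The rate announced in Theorem \ref{thm2} is
\begin{equation}\label{rate}
\frac{x^3}{3I^2}\sim\frac{3+2\sqrt2}{12}\,\frac{x^3}{\log x}.
\end{equation}

\subsection{Auxiliary results}\label{sec31}
By \textbf{A2} and translation invariance, we may assume that $\varphi$ is bounded below by a positive constant on $\{|z|\le2r_0\}$. Take $N=\lfloor x/\ell^2\rfloor$, so that $\eta\sim\ell^3/x$. Consider three independent objects:
\begin{itemize}
\item a Brownian motion $B$, with $B_0$ uniform on $\{|z|\le r_0\}$;
\item a vector $Y$ with density $\rho(y)=\frac2\pi(1-|y|^2)^+$, for which $\bE|Y|^2=\frac13$ and $\int\rho^2=\frac4{3\pi}$;
\item a continuous path $K$, linear on each $[t_n,t_{n+1}]$, with $K_0=0$ and $K_{t_{n+1}}-K_{t_n}=\sqrt{\ell\tau_n}\,\zeta_n$, where the $\zeta_n$ are independent standard Gaussian vectors.
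\end{itemize}
Set
\[
X_t=B_t+h(t),\qquad h(t)=b(t)Y+K_t,\qquad b(t)=\sqrt{8a(t)s(t)} .
\]
The term $b(t)Y$ spreads the paths out. The term $K_t$ separates two paths soon after they meet.

\begin{lemma}\label{lem-overlap}
Let $X'$ be an independent copy of $X$. As $x\to\infty$, for small $\eps$,
\[
\bE\big[e^{L_T(X,X')}-1\big]\le(1+o(1))\frac{2I^2}{3x}.
\]
\end{lemma}

\begin{proof}
Let $D=X'-X$. Let $\mathcal G_t$ be generated by $Y,Y'$, by $B,B'$ up to time $t$, and by the $\zeta_n,\zeta'_n$ with $t_n\le t$. Then $D$ is adapted. For $t<t'$, the law of $D_{t'}$ given $\mathcal G_t$ is an isotropic Gaussian, with variance at least $2(t'-t)$ per coordinate.

Suppose that $t\in[t_n,t_{n+1})$ and $t'-t>3\eta s(t)$. Then $t'\in[t_m,t_{m+1})$ for some $m\ge n+2$, and $t'-t\le4\sum_{n<i<m}\tau_i$. The variables $\zeta_i,\zeta'_i$ with $n<i<m$ therefore contribute at least $\ell(t'-t)/2$ to the conditional variance. Since $J_\eps$ is a probability density bounded by $C\eps^{-2}$, we obtain
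\[
\bE[J_\eps(D_{t'})\mid\mathcal G_t]\le k(t,t'):=
\begin{cases}
\min\big(C\eps^{-2},\frac1{4\pi(t'-t)}\big)&\text{if }t'-t\le3\eta s(t),\\[1mm]
\frac1{\ell(t'-t)}&\text{otherwise.}
\end{cases}
\]
Put $\cK f(t)=\int_t^Tk(t,t')f(t')\,dt'$. Expanding the exponential in time-ordered integrals and conditioning successively, we get
\begin{equation}\label{expand}
\bE\big[e^{L_T}-1\big]\le\int_0^T\bE J_\eps(D_t)\;\beta^2\sum_{m\ge0}(\beta^2\cK)^m1(t)\,dt .
\end{equation}

We bound the series by a supersolution. As $\log(T/(\eta s_0))\le3\ell$, the range $t'-t>3\eta s(t)$ contributes at most $3$ to $\cK1(t)$. Hence
\[
\cK1(t)\le\frac1{4\pi}\Big(\log\frac{\eta s(t)}{\eps^2}+C\Big).
\]
For a constant $C_1$ to be chosen, let
\[
\gamma(t)=\frac{4\pi}{\log(1/(\eta s(t)))-C_1}=(1+o(1))\frac{4\pi}{\Lambda(t)} .
\]
For large $x$ the function $\gamma$ varies by a factor at most $3$ on $[0,T]$, and $\gamma'=\gamma^2/(4\pi s)$. Thus, for $t'\ge t$,
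\[
0\le\gamma(t')-\gamma(t)\le2\gamma(t)\min\Big(1,\frac{t'-t}{s(t)}\Big),
\]
and so $\int_t^Tk(t,t')(\gamma(t')-\gamma(t))\,dt'\le C\gamma(t)$. Together with \eqref{beta}, this gives
\[
\cK\gamma(t)\le\frac{\gamma(t)}{\beta^2}-\frac{\gamma(t)}{4\pi}\Big(\log\frac1{\eta s(t)}-C_2\Big),
\]
where $C_2$ does not depend on $C_1$. Taking $C_1=C_2$, we get $\beta^2(1+\cK\gamma)\le\gamma$. By induction on the partial sums, $\beta^2\sum_m(\beta^2\cK)^m1\le\gamma$.

Finally, $D_t$ is the sum of $b(t)(Y'-Y)$ and an independent vector. So its density is at most $b(t)^{-2}\int\rho^2=1/(6\pi a(t)s(t))$. By \eqref{expand} and \eqref{ints},
\[
\bE\big[e^{L_T}-1\big]\le(1+o(1))\int_0^T\frac{4\pi}{\Lambda}\,\frac{dt}{6\pi as}=(1+o(1))\frac{2I^2}{3x}.\qedhere
\]
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{thm2}}\label{sec32}
Let
\[
S=\int_0^T\dot h\cdot dB+\frac12\int_0^T|\dot h|^2\,dt .
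\]
Since $b(0)^2=O(\ell^{-1/2})$, for large $x$ the density of $X_0$ given $(Y,K)$ is at most $C\varphi$. The Cameron--Martin formula, applied given $(Y,K)$, yields
\begin{equation}\label{CM}
Z_\eps(\varphi)\ge C^{-1}\,\bE\big[e^{-S}\cE(X)\big].
\end{equation}
We have $\dot b/b=\frac1{2s}(1+\frac1{2\Lambda})$. Therefore $\frac12\int\dot b^2\,dt\sim\int(a/s)\,dt=x$. Also $\bE\int|\dot K|^2\,dt=2\ell N=o(x)$, and the stochastic integral in $S$ has second moment $O(x)$. Consequently
\begin{equation}\label{action}
S/x-|Y|^2\to0\quad\text{in probability, as }x\to\infty.
\end{equation}

Fix an integer $m>3$. For $1\le i\le m$ let
\[
\Omega_i=\Big\{\frac{i-1}m\le|Y|^2<\frac im\Big\},\qquad
\Omega'_i=\Omega_i\cap\Big\{S\le\frac{i+1}m\,x\Big\},
\]
and put $w_i=\bP(\Omega_i)$, $W_i=\bE[\cE(X)\mid\Omega'_i]$. The weights $w_i$ do not depend on $x$, and $\bP(\Omega'_i)\to w_i$ by \eqref{action}. By \eqref{CM}, for each $i$,
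\[
\log Z_\eps(\varphi)\ge-\frac{i+1}m\,x-C_m+\log W_i .
\]
Average these inequalities with the weights $w_i$. Since $\bE|Y|^2=\frac13$, we obtain
\begin{equation}\label{decomp}
\log Z_\eps(\varphi)\ge-\Big(\frac13+\frac2m\Big)x-C_m+\sum_{i=1}^mw_i\log W_i .
\end{equation}

The variable $\sum_iw_iW_i$ equals $\bE[f\cE(X)]$, where the density $f=\sum_iw_i\one_{\Omega'_i}/\bP(\Omega'_i)$ is at most $1+o(1)$. As $L_T\ge0$, Lemma \ref{lem-overlap} gives
\[
\Var\Big(\sum_iw_iW_i\Big)\le(1+o(1))\,\bE\big[e^{L_T}-1\big]\le(1+o(1))\frac{2I^2}{3x},
\]
and this bound tends to $0$. By \eqref{decomp} and Lemma \ref{lem-var}, for small $\eps$,
\[
\log\PP\big(Z_\eps(\varphi)<2e^{-x}\big)\le-(1+o(1))\Big(\frac23-\frac2m\Big)^2x^2\cdot\frac{3x}{4I^2}.
\]
By Lemma \ref{lem-conv} and the portmanteau theorem for open sets, the same bound holds for $\SZ(\varphi)$. Letting $x\to\infty$ and then $m\to\infty$, we conclude that
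\begin{equation}\label{upper}
\log\PP\big(\SZ(\varphi)\le e^{-x}\big)\le-(1+o(1))\frac{x^3}{3I^2}.
\end{equation}

\section{Change of measure and proof of the lower bounds}\label{sec4}

In Section \ref{sec41} we construct a random shift of the noise which acts on the paths like a prescribed killing potential, and we compute its cost. A parabolic potential gives Theorem \ref{thm2} in Section \ref{sec42}. A Gaussian potential gives Theorem \ref{thm3} in Section \ref{sec43}.

We assume from now on, as we may, that $\int\varphi=1$, and write $\bP_\varphi=\int\varphi(z)\bP_z\,dz$. Define the size-biased law of $(B,\xi)$ by
\[
d\widehat\PP=\cE(B)\,d\bP_\varphi\,d\PP .
\]
Under $\widehat\PP$ the path $B$ has law $\bP_\varphi$, and $\widehat\xi=\xi-v_B$ is a white noise independent of $B$.

\subsection{Auxiliary results}\label{sec41}
In the next two lemmas, $\bE^w$ refers to independent Brownian motions $B,B'$ started at $0,w$. Under $\bE^{w,w'}$ there is a third one, $B''$, started at $w'$. We write $L_t=L_t(B,B')$. The difference $D=B'-B$ has transition density $p_{2t}$ and is independent of the midpoint $\overline B=(B+B')/2$. Recall the function $g$ from \eqref{g}.

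\begin{lemma}\label{lem-two}
As $\tau\to0$, for small $\eps$,
\[
\sup_{w}\beta^2\bE^we^{L_\tau}\le(1+o(1))g(\tau),\qquad
\inf_{|w|\le2\eps}\beta^2\bE^we^{L_\tau}\ge(1-o(1))g(\tau).
\]
\end{lemma}

\begin{proof}
Let $f(t)=\beta^2\bE^we^{L_t}$ and $\widetilde f(s)=s^{-1}\int_0^\infty e^{-t/s}f(t)\,dt$. Expanding the exponential, we find
\[
\widetilde f(s)=\beta^2\sum_{m\ge0}(\beta^2\cK_s)^m1(w),\qquad
\cK_s\chi=\int_0^\infty e^{-t/s}\,p_{2t}*(J_\eps\chi)\,dt .
\]
We have $p_{2t}*J_\eps\le\min(C\eps^{-2},1/(4\pi t))$ everywhere. On $\{|w|\le2\eps\}$, which contains the support of $J_\eps$, we also have $p_{2t}*J_\eps\ge e^{-4\eps^2/t}/(4\pi t)$. So $4\pi\cK_s1\le\log(s/\eps^2)+C$ everywhere, and $4\pi\cK_s1\ge\log(s/\eps^2)-C$ on that disc. Summing the geometric series and using \eqref{beta}, we get, for small $s$,
\[
\widetilde f(s)\le\frac{4\pi}{\log(1/s)-C}\quad\text{for all }w,\qquad
\widetilde f(s)\ge\frac{4\pi}{\log(1/s)+C}\quad\text{for }|w|\le2\eps .
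\]
Since $f$ is non-decreasing, for every $\delta>0$,
\[
\widetilde f(\delta\tau)-2e^{-1/(2\delta)}\widetilde f(2\delta\tau)\le f(\tau)\le e^\delta\,\widetilde f(\tau/\delta).
\]
Divide by $g(\tau)$, let $\tau\to0$, and then let $\delta\to0$.
\end{proof}

For $R\ge1$, let $\Gamma(B,B')$ be the event
\[
|D_0|\le R\sqrt\tau,\qquad|D_\tau|\le R\sqrt\tau,\qquad\sup_{t\le\tau}|\overline B_t-\overline B_0|\le R\sqrt\tau .
\]

\begin{lemma}\label{lem-three}
For every $\delta>0$ there are $R$ and $C_R$ such that, for all small enough $\tau$ and for small $\eps$,
\begin{gather}
\int\bE^w\big[e^{L_\tau}-1\big]\,dw\le(1+\delta)\tau g(\tau),\label{m1}\\
\int\bE^w\big[\one_{\Gamma(B,B')}(e^{L_\tau}-1)\big]\,dw\ge(1-\delta)\tau g(\tau),\label{m2}\\
\iint\bE^{w,w'}\big[\one_{\Gamma(B,B')\cap\Gamma(B,B'')}\,e^{L_\tau(B,B')+L_\tau(B,B'')+L_\tau(B',B'')}\big]\,dw\,dw'\le C_R\tau^2.\label{m3}
\end{gather}
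\end{lemma}

\begin{proof}
Write $e^{L_\tau}-1=\int_0^\tau e^{L_\tau-L_t}\,dL_t$. By the Markov property and the symmetry of $p_{2t}$, for every Borel set $O\subset\R^2$,
\begin{equation}\label{first}
\int_O\bE^w\big[e^{L_\tau}-1\big]\,dw=\int_0^\tau\!\!\int J_\eps(w)\,\bP^w(D_t\in O)\,\beta^2\bE^we^{L_{\tau-t}}\,dw\,dt .
\end{equation}
For $O=\R^2$ this is $(1+o(1))\tau g(\tau)$ by Lemma \ref{lem-two}. Indeed, for the lower bound one can keep the times with $\tau-t\ge\delta'\tau$, and $g(\delta'\tau)\sim g(\tau)$ for each $\delta'>0$. In particular \eqref{m1} holds.

For $O=\{|w|>R\sqrt\tau\}$, the right side of \eqref{first} is at most $CR^{-2}\tau g(\tau)$. This bounds the loss caused by the first condition in $\Gamma$. The second condition causes the same loss, by time reversal. The third one is independent of $D$ and fails with probability at most $CR^{-2}$. This proves \eqref{m2} for $R$ large.

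On the event in \eqref{m3}, the three paths start and end within distance $2R\sqrt\tau$ of the origin. Rescale time by $\tau$ and space by $\sqrt\tau$. This produces the factor $\tau^2$ and changes $J_\eps$ into $J_{\eps'}$, where $\eps'=\eps/\sqrt\tau$. The integral increases if we then replace $\beta_\eps$ by $\beta_{\eps'}$. Finally, average over a common translation of the three paths in the unit disc. The left side of \eqref{m3} is thus at most $\pi^{-1}\tau^2\,\EE Z_{\eps'}(\chi,\chi)^3$, where the time horizon is $1$ and $\chi=\one_{\{|z|\le2R+1\}}$. Now apply \eqref{GQT}.
\end{proof}

We can now define the shift. Take a grid as in \eqref{grid}, put $g_n=g(\tau_n)$, and let $\theta_0,\dots,\theta_{N-1}$ be bounded, continuous, non-negative functions in $L^2(\R^2)$. For $t\in[t_n,t_{n+1})$ set
\begin{equation}\label{control}
u(t,y)=\theta_n(y)\int\bE'_{t_n,z}\big[\cE_{t_n,t}(B')\,\beta j_\eps(y-B'_t)\big]\,dz .
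\end{equation}
Here $\bE'_{t_n,z}$ averages over a Brownian motion $B'$ started from $z$ at time $t_n$, and $\cE_{t_n,t}$ is defined like $\cE$, with the time interval $[t_n,t]$. Thus $u\ge0$ is a progressive functional of $\xi$. The action of this shift on the path $B$ is
\[
A=\langle u,v_B\rangle .
\]

\begin{lemma}\label{lem-control}
For every $\delta\in(0,1/4)$ there are $R\ge1$ and $c>0$ with the following property. Let $k>0$, and suppose that $\tau_n\le c$ and $k\tau_n\|\theta_n\|_\infty\le cg_n$ for all $n$. Put
\[
\theta_n^-(y)=\inf_{|y'-y|\le2R\sqrt{\tau_n}}\theta_n(y'),\qquad\Sigma=\sum_{n<N}\tau_ng_n\theta_n^-(B_{t_n}).
\]
Then, for small $\eps$,
\begin{align}
\EE\|u\|^2&\le(1+\delta)\sum_{n<N}\tau_ng_n\int\theta_n^2,\label{cost}\\
\widehat\EE e^{-kA}&\le\big(\bE_\varphi e^{-k\Sigma}\big)^{1-2\delta}.\label{effect}
\end{align}
\end{lemma}

\begin{proof}
Take $R$ from Lemma \ref{lem-three}. Write $u(t,y)^2$ as an integral over two paths, use \eqref{cov}, and integrate out their common translation. This gives
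\[
\EE u(t_n+t,y)^2=\theta_n(y)^2\int\bE^w\big[\beta^2J_\eps(D_t)e^{L_t}\big]\,dw,\qquad0\le t<\tau_n .
\]
Integrating in $t$ and $y$ and using \eqref{m1}, we get \eqref{cost}.

We turn to \eqref{effect}. Under $\widehat\PP$ we have
\[
\cE_{t_n,t}(B')=\widehat\cE_{t_n,t}(B')\,e^{L_{t_n,t}},\qquad L_{t_n,t}=\beta^2\int_{t_n}^tJ_\eps(B'_s-B_s)\,ds,
\]
where $\widehat\cE$ is built from $\widehat\xi$. Let $\Gamma_n$ be the event $\Gamma(B,B')$ for the interval $[t_n,t_{n+1}]$. If $j_\eps(y-B_t)j_\eps(y-B'_t)>0$, then $|y-\overline B_t|\le\eps$. On $\Gamma_n$ this forces $|y-B_{t_n}|\le2R\sqrt{\tau_n}$. Inserting $\one_{\Gamma_n}$ in \eqref{control} and integrating in $y$, we obtain
\begin{equation}\label{walk}
A\ge\sum_{n<N}\theta_n^-(B_{t_n})A_n,\qquad
A_n=\int\bE'_{t_n,z}\Big[\one_{\Gamma_n}\int_{t_n}^{t_{n+1}}\widehat\cE_{t_n,t}(B')\,d\big(e^{L_{t_n,t}}\big)\Big]dz .
\end{equation}

The variable $A_n$ is determined by $(B,\widehat\xi)$ up to time $t_{n+1}$. It is a function of the increments of $B$ on $[t_n,t_{n+1}]$ and of the noise $\widehat\xi$ on this interval, translated by $B_{t_n}$. Hence it is independent of $(B,\widehat\xi)$ up to time $t_n$. The $A_n$ are the steps of our associated random walk. Averaging over $\widehat\xi$ first, we see that $\widehat\EE A_n$ equals the left side of \eqref{m2}, and that $\widehat\EE A_n^2$ is at most the left side of \eqref{m3}. So, for $0\le y\le k\|\theta_n\|_\infty/\delta$,
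\[
\widehat\EE e^{-yA_n}\le\exp\big(-y(1-\delta)\tau_ng_n+\tfrac12y^2C_R\tau_n^2\big)\le\exp\big(-y(1-2\delta)\tau_ng_n\big),
\]
provided that $c\le2\delta^2/C_R$. By \eqref{walk} and successive conditioning,
\[
\widehat\EE\exp\Big(-\frac k\delta\big(A-(1-2\delta)\Sigma\big)\Big)\le1 .
\]
H\"older's inequality with exponents $1/\delta$ and $1/(1-\delta)$, followed by Jensen's inequality, now gives
\[
\widehat\EE e^{-kA}\le\Big(\bE_\varphi e^{-k\frac{1-2\delta}{1-\delta}\Sigma}\Big)^{1-\delta}\le\big(\bE_\varphi e^{-k\Sigma}\big)^{1-2\delta}.\qedhere
\]
\end{proof}

The last lemma turns these estimates into a lower bound on the left tail. Let $M=\iint u\,d\xi$ be the It\^o integral of $u$.

\begin{lemma}\label{lem-girsanov}
Let $\delta\in(0,1/4)$ and $\sigma^2\ge\max(\EE\|u\|^2,4\delta^{-3})$. Put
\[
H=\big\{\|u\|^2\le(1+\delta)\sigma^2,\ |M|\le\delta\sigma^2\big\}.
\]
Then, for all $\lambda,z>0$,
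\[
\PP\big(Z_\eps(\varphi)\le z\big)\ge e^{-(\lambda^2(1+\delta)/2+\lambda\delta)\sigma^2}\Big(\frac\delta2-\frac1z\,\widehat\EE\big[\one_He^{-\lambda A}\big]\Big).
\]
\end{lemma}

\begin{proof}
The inequalities of Markov and Chebyshev give $\PP(H)\ge\frac\delta{1+\delta}-\frac1{\delta^2\sigma^2}\ge\frac\delta2$.

Let $\bar u$ equal $u$ until $\int_0^t\!\int u^2$ exceeds $(1+\delta)\sigma^2$, and $0$ afterwards. By Girsanov's theorem, $\xi-\lambda\bar u$ is a white noise under the probability with density
\[
\exp\Big(\lambda\iint\bar u\,d\xi-\frac{\lambda^2}2\|\bar u\|^2\Big).
\]
On $H$ we have $\bar u=u$, and this density is at least the exponential factor in the statement. Also on $H$, the variable $Z_\eps(\varphi)$ computed in the shifted noise equals $Z'=\bE_\varphi[\cE(B)e^{-\lambda A}]$. It remains to observe that
\[
\PP\big(H\cap\{Z'>z\}\big)\le z^{-1}\EE[\one_HZ']=z^{-1}\widehat\EE\big[\one_He^{-\lambda A}\big].\qedhere
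\]
\end{proof}

\subsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}\label{sec42}
Fix $\delta\in(0,1/4)$ and take $R$ from Lemma \ref{lem-control}. We use the parameters \eqref{param}, now with $N=\lceil x\ell^3\rceil$. Then $\eta\sim1/(x\ell^2)$ and $g_n\sim4\pi/\Lambda(t_n)$ uniformly in $n$. With $a_n=a(t_n)$, define
\[
V_n(y)=\Big(\frac{a_n}{s_n}-\frac{|y|^2}{(8+4\eta)s_n^2}\Big)^+,\qquad
\theta_n(y)=\frac1{g_n}\sup_{|y'-y|\le2R\sqrt{\tau_n}}V_n(y').
\]
Then $g_n\theta_n^-\ge V_n$. Moreover $\max_n\tau_n\to0$ and $\tau_n\|\theta_n\|_\infty/g_n=\eta a_n/g_n^2=O(1/\ell)$. So Lemma \ref{lem-control} applies with $k=1$ for large $x$.

We first compute the cost. The support of $V_n$ is a disc of squared radius $(8+4\eta)a_ns_n$, which is much larger than $\tau_n$. Hence, uniformly in $n$,
\[
g_n^2\int\theta_n^2\sim\int V_n^2\sim\frac{8\pi a_n^3}{3s_n}.
\]
By \eqref{ints},
\[
\sum_{n<N}\tau_ng_n\int\theta_n^2\sim\frac23\int_0^T\frac{\Lambda a^3}{s}\,dt=\frac{2x^3}{3I^2}.
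\]
In view of \eqref{cost}, we may take $\sigma^2=(1+2\delta)\,2x^3/(3I^2)$ in Lemma \ref{lem-girsanov}.

Next we estimate the effect. We have
\[
\Sigma\ge\sum_{n<N}\eta a_n-\sum_{n<N}c_n|B_{t_n}|^2,\qquad
c_n=\frac{\eta}{(8+4\eta)s_n}=\frac1{4s_n}-\frac1{4s_n+2\tau_n},
\]
and $\sum_n\eta a_n\sim x$ by \eqref{ints}. A Gaussian integration gives
\[
\bE_\varphi\Big[\exp\frac{|B_{t_{n+1}}|^2}{4s_{n+1}}\,\Big|\,B_{t_n}\Big]=\frac{1+\eta}{1+\eta/2}\,\exp\frac{|B_{t_n}|^2}{4s_n+2\tau_n}.
\]
Therefore the sequence
\[
\frac1{s_n}\exp\Big(\sum_{i<n}c_i|B_{t_i}|^2+\frac{|B_{t_n}|^2}{4s_n}\Big)
\]
is a supermartingale. Since $B_0$ is bounded and $1/s_0=x/\sqrt\ell$,
\[
\bE_\varphi\exp\Big(\sum_{n<N}c_n|B_{t_n}|^2\Big)\le\frac{s_N}{s_0}\,e^{C/s_0}=e^{o(x)} .
\]
By \eqref{effect}, it follows that $\widehat\EE e^{-A}\le e^{-(1-2\delta+o(1))x}$.

Apply Lemma \ref{lem-girsanov} with $\lambda=1$ and $z=e^{-(1-3\delta)x}$. For large $x$ and small $\eps$,
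\[
\PP\big(Z_\eps(\varphi)\le e^{-(1-3\delta)x}\big)\ge\frac\delta4\exp\Big(-(1+3\delta)(1+2\delta)\frac{x^3}{3I^2}\Big).
\]
By the portmanteau theorem for closed sets, this also holds for $\SZ(\varphi)$. As $\delta$ is arbitrary, this bound, \eqref{upper} and \eqref{rate} prove Theorem \ref{thm2}.

For Corollary \ref{cor}, note that
\[
\sup_{x>0}e^{\lambda x}\,\PP\big(\SZ(\varphi)\le e^{-x}\big)\le\EE\SZ(\varphi)^{-\lambda}\le1+\lambda\int_0^\infty e^{\lambda x}\,\PP\big(\SZ(\varphi)\le e^{-x}\big)\,dx .
\]
Substitute $x=y\sqrt{\lambda\log\lambda}$. Theorem \ref{thm2} and Laplace's method give
\[
\lim_{\lambda\to\infty}\frac{\log\EE\SZ(\varphi)^{-\lambda}}{\lambda^{3/2}\sqrt{\log\lambda}}=\max_{y\ge0}\Big(y-\frac{3+2\sqrt2}6\,y^3\Big).
\]
The maximum is attained at $y=2-\sqrt2$ and equals $(4-2\sqrt2)/3$.\qed

\subsection{Proof of Theorem \ref{thm3}}\label{sec43}
In this subsection $\varphi=\varphi_r$ and $\ell=\log(1/r)$. By Theorem \ref{thm1}, the function
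\[
q_r(p)=\frac{\log\EE\SZ(\varphi_r)^p}{p(p-1)\log\ell}
\]
is non-decreasing on $\R\setminus\{0,1\}$. By \eqref{LZ}, $q_r(n)\to\frac12$ for all integers $n\ge2$. The cases $p=0,1$ are trivial. It is therefore enough to prove that, for every $\lambda>0$,
\begin{equation}\label{goal}
\liminf_{r\to0}q_r(-\lambda)\ge\tfrac12 .
\end{equation}
Fix $\lambda>0$ and $\delta\in(0,1/4)$. Below, $O(\delta)$ stands for a quantity bounded by $\delta$ times a constant depending only on $\lambda$.

Use the grid \eqref{grid} with $s_0=r^2$ and $N=\lceil\ell^3\rceil$, so that $\eta\sim2/\ell^2$. Then $\max_ng_n=O(1/\log\ell)$, and
\begin{equation}\label{loglog}
\sum_{n<N}\frac{\eta g_n}{4\pi}\sim\int_{r^2}^{T+r^2}\frac{ds}{s\log(1/(\eta s))}\sim\log\ell .
\end{equation}
With $R$ from Lemma \ref{lem-control}, take
\[
\theta_n(y)=\sup_{|y'-y|\le2R\sqrt{\tau_n}}p_{s_n}(y').
\]
We have $\max_n\tau_n\to0$ and $\tau_n\|\theta_n\|_\infty/g_n=O(\eta\ell)\to0$. So, for each fixed $k$, Lemma \ref{lem-control} applies when $r$ is small. Also $\int\theta_n^2\sim1/(4\pi s_n)$ uniformly in $n$. By \eqref{cost} and \eqref{loglog}, we may take $\sigma^2=(1+2\delta)\log\ell$ in Lemma \ref{lem-girsanov}.

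To estimate the effect, put $Y_n=B_{t_n}/\sqrt{s_n}$, so that
\[
\Sigma\ge\Sigma':=\sum_{n<N}\eta g_n\,p_1(Y_n).
\]
Since $\varphi_r\le4p_{r^2}$, we may give $B_0$ the density $p_{r^2}$, at the price of a factor $4$. Then the $Y_n$ are standard Gaussian vectors with correlations $(1+\eta)^{-|n-m|/2}$. Their joint covariance matrix has norm at most $C/\eta$. Hence $\Sigma'$ is a function of independent standard Gaussian variables whose squared Lipschitz constant is at most $C\eta\sum_ng_n^2=O(1)$. Its mean is the sum in \eqref{loglog}. Gaussian concentration gives $\bE_\varphi e^{-k\Sigma}\le\ell^{-k+o(1)}$. By \eqref{effect}, for each fixed $k$, small $r$ and small $\eps$,
\begin{equation}\label{effect2}
\widehat\EE e^{-kA}\le\ell^{-k(1-3\delta)}.
\end{equation}

This time we also make use of the event $H$. Under $\widehat\PP$ we have $M=\widehat M+A$, where $\widehat M=\iint u\,d\widehat\xi$ is the terminal value of a local martingale with quadratic variation $\|u\|^2$. Let $q=1/(1-\delta)$. By the definition of $H$,
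\[
\one_H\le\exp\Big(\delta\sigma^2-M+\frac q2\big((1+\delta)\sigma^2-\|u\|^2\big)\Big)
=\ell^{\frac12+O(\delta)}\,e^{-A}\,e^{-\widehat M-q\|u\|^2/2}.
\]
The last factor has $q$-th moment at most $1$ under $\widehat\PP$. By H\"older's inequality and \eqref{effect2} with $k=(\lambda+1)/\delta$,
\[
\widehat\EE\big[\one_He^{-\lambda A}\big]\le\ell^{\frac12+O(\delta)}\big(\widehat\EE e^{-(\lambda+1)A/\delta}\big)^\delta\le\ell^{-\lambda-\frac12+C_\lambda\delta}.
\]
Take $z=\ell^{-\lambda-\frac12+(C_\lambda+1)\delta}$. Lemma \ref{lem-girsanov} gives, for small $r$ and small $\eps$,
\[
\PP\big(Z_\eps(\varphi_r)\le z\big)\ge\frac\delta4\,\ell^{-\lambda^2/2+O(\delta)}.
\]
The same bound holds for $\SZ(\varphi_r)$, by the portmanteau theorem. Thus
\[
\EE\SZ(\varphi_r)^{-\lambda}\ge z^{-\lambda}\,\PP\big(\SZ(\varphi_r)\le z\big)\ge\frac\delta4\,\ell^{\lambda(\lambda+1)/2+O(\delta)}.
\]
Letting $r\to0$ and then $\delta\to0$, we obtain \eqref{goal}, and Theorem \ref{thm3} follows.\qed

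\end{document}
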